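\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lemma}[Th]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Conj}[Th]{Conjecture}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\Wr}{\operatorname{Wr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Equations with nested exponentials and algebraic functions]
{Zeros of equations with nested exponentials and algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zilber conjectured that every free rotund subvariety of
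$\C^n\times(\C^\times)^n$ has a Zariski dense set of points of the form
$(z,e^z)$. We consider the varieties that encode one equation, in any number
of unknowns, in which exponentials and algebraic functions are nested to any
depth. We prove the conjecture for all irredundant varieties of this kind, in
particular for all perfectly rotund ones. The existence of solutions was
known when the equation contains no roots or divisions, and when it has one
unknown and no nesting. In the latter case Mantova and Masser asked about
Zariski density, and our theorem settles the example they proposed.
\end{abstract}
\maketitle

\section{Motivation and Summary}

A system of equations built from algebraic functions and exponentials can be
turned into an intersection problem. One introduces a variable $z_j$ for each
exponent and a variable $w_j$ for its exponential. The system then defines an
algebraic subvariety $V$ of $\C^n\times(\C^\times)^n$, and its solutions are
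the points of $V$ with $w_j=e^{z_j}$ for all $j$. Zilber's
Exponential-Algebraic Closedness conjecture \cite{Zi} says that such points
exist unless there is an evident algebraic obstruction. Bays and Kirby
\cite{BK} showed that it implies the quasiminimality of the complex
exponential field.

The conjecture has been open even for one equation. Henson and Rubel \cite{HR}
proved that a function built from variables and constants by addition,
multiplication and exponentiation has a zero unless it is the exponential of
such a function. Divisions and roots introduce essential singularities and
branching. Mantova and Masser \cite{MM} overcame this for equations in one
unknown in which every exponent is an algebraic function of that unknown, such
as $e^z+e^{1/z}=1$. They left open whether the solutions are Zariski dense
in $V$, and gave
\begin{equation}\label{e:MM}
e^z+e^{\sqrt[9]{1-z^9}}=1
\end{equation}
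as an example where this was not known. Neither result applies when a root or
a quotient of exponentials appears inside an exponent, as in
\begin{equation}\label{e:example}
e^{1/z}+\exp\frac{\sqrt{1+e^z}}{e^z-z}=z .
\end{equation}
Here the branch points and the essential singularities both accumulate at
infinity.

We treat one equation with arbitrary nesting and any number of unknowns. We
prove that its solutions are Zariski dense in $V$ whenever $V$ is additively
free and irredundant (Theorem~\ref{T:main}). Irredundancy excludes only one
situation: the equation reduces to an equation in one unknown, and $V$ carries
further exponentials that this equation does not use. That situation is not
settled here (see Remark~\ref{R:redundant}), and neither is the conjecture
for systems of several equations.

The proof has three parts. First, by passing repeatedly to a neighborhood of a
pole of an exponent, we find a finite branched cover of a punctured disc on
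which all the exponents are holomorphic and one of them is unbounded. With a
suitable choice of the unknowns this gives a holomorphic curve whose Zariski
closure contains $V$ as a hypersurface (Section 4). Second, we show that such
a curve meets a hypersurface in a Zariski dense set, unless the hypersurface
is invariant under a subtorus (Sections 3 and 6). This step uses Nevanlinna
theory (Appendix A). Third, we deal with invariant varieties by induction,
using Ax's theorem (Section 5 and Appendix B).

{\it Remarks.}
Our Theorem~\ref{T:general} is close to known results on entire curves.
Corvaja and Noguchi \cite{CN} proved a density theorem of this type for an
entire curve and a fixed divisor in a semiabelian variety. For functions on
$\C$, Levin and Wang \cite{LW} proved a gcd estimate with moving targets, and
Guo, Sun and Wang \cite{GSW} proved a truncated second main theorem. We need
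statements of this kind on a branched cover of a punctured disc, and we prove
them directly. The use of Wronskians to bound a gcd goes back to Corvaja and
Zannier \cite{CZ}, and we handle moving coefficients by a device of
Steinmetz \cite{St}.

\section{Zilber's conjecture and the varieties that encode one equation}

Let $G^n=\C^n\times(\C^\times)^n$, with coordinates
$(z,w)=(z_1,\dots,z_n,w_1,\dots,w_n)$. A point of $G^n$ is
{\it exponential} if $w_j=e^{z_j}$ for all $j$. A {\it variety} is an
irreducible Zariski closed subset of $G^n$. For $\mu\in\Z^n$ we write
$\mu z=\sum\mu_jz_j$ and $w^\mu=\prod w_j^{\mu_j}$.

Linearly independent vectors $\mu_1,\dots,\mu_r\in\Z^n$ define a map
$$G^n\to G^r,\qquad
(z,w)\mapsto(\mu_1z,\dots,\mu_rz,w^{\mu_1},\dots,w^{\mu_r}),$$
which sends exponential points to exponential points. The Zariski closure of
the image of a variety $V$ is called a {\it quotient of $V$ of rank $r$}.
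When the $\mu_i$ form a basis of $\Z^n$, the map is an automorphism of $G^n$,
and we call it a {\it change of basis}.

\begin{Def}
A variety $V\subset G^n$ is {\it additively free} if no $\mu z$ with
$\mu\ne0$ is constant on $V$. It is {\it free} if, in addition, no $w^\mu$
with $\mu\neq0$ is constant on $V$. It is {\it rotund} if every quotient of
rank $r$ has dimension at least $r$. It is {\it irredundant} if every quotient
of rank $r$, where $0<r<n$, has dimension greater than $r$. It is a
{\it cylinder} if it is invariant under a subtorus of
$\{0\}\times(\C^\times)^n$ of positive dimension.
\end{Def}

These properties are preserved by changes of basis. Free irredundant varieties
of dimension $n$ are called {\it perfectly rotund} \cite{BK}.

\begin{Conj}[Zilber]\label{Conj:EAC}
The exponential points of a free rotund variety are Zariski dense in it.
\end{Conj}

The conjecture is often stated as the existence of one exponential point. The
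two forms are equivalent when taken for all varieties, but existence within a
given class of varieties does not imply density within that class. Besides
the theorem of Henson and Rubel, the main known cases of existence are the
following (see the survey \cite{AG}):
\begin{itemize}
\item[1.] $n=1$ (Marker \cite{Ma}), and more generally $V$ projects
dominantly to $\C^n$ (Brownawell and Masser \cite{BM}).
\item[2.] $V$ is the product of a linear subspace of $\C^n$ and a subvariety
of $(\C^\times)^n$ (Gallinaro \cite{Ga}).
\item[3.] The projection of $V$ to $\C^n$ is a curve (Mantova and Masser
\cite{MM}).
\end{itemize}

We now describe the varieties that come from one equation. Regard the
coordinates as elements of the function field $\C(V)$, and order them as
\begin{equation}\label{e:order}
z_1,\ w_1,\ z_2,\ w_2,\ \dots,\ z_n,\ w_n .
\end{equation}
A coordinate is {\it dependent} if it is algebraic over the field generated
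over $\C$ by its predecessors in \eqref{e:order}. Otherwise it is
{\it independent}.

\begin{Def}
A variety $V\subset G^n$ is {\it nested} if at most one of the coordinates
$w_1,\dots,w_n$ is dependent.
\end{Def}

An independent $z_j$ is an unknown. A dependent $z_j$ is an algebraic
function of the earlier unknowns and exponentials. A dependent $w_j$ gives an
equation, which says that $e^{z_j}$ equals such an algebraic function. For
example, \eqref{e:example} corresponds to the nested variety in $G^3$ on which
$z_1,w_1,w_2$ are algebraically independent and
\begin{equation}\label{e:exampleV}
z_2=\frac1{z_1},\qquad z_3=\frac{\sqrt{1+w_1}}{w_1-z_1},\qquad w_3=z_1-w_2 .
\end{equation}
A variety of dimension at least $n$ whose projection to $\C^n$ is a curve is
nested, since at most one of its coordinates $z_j$ is independent.

\begin{Lemma}\label{L:quotient}
Every quotient of a nested variety is nested after a change of basis. An
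additively free nested variety is rotund.
\end{Lemma}
\begin{proof}
Let the quotient be given by $\mu_1,\dots,\mu_r$, and let $j_i$ be the
position of the last nonzero entry of $\mu_i$. After integral row operations
we may assume that $j_1<\dots<j_r$. The predecessors of $w^{\mu_i}$ then lie
in the field generated by the predecessors of $w_{j_i}$. If $w_{j_i}$ is
transcendental over this field, so is $w^{\mu_i}$. Hence at most one
$w^{\mu_i}$ is dependent. If the variety is additively free, then $\mu_1z$ is
also independent, so the quotient has dimension at least $r$.
\end{proof}

Thus Conjecture~\ref{Conj:EAC} applies to every free nested variety.

\section{Intersections of an exponential curve with a hypersurface}

The analytic content of the paper is a theorem on holomorphic curves near an
isolated singularity. We state it now and apply it in the next two sections.

Let $\Delta=\{x\in\C:|x|>1/2\}$, regarded as a punctured disc around
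infinity. We write $\M(S)$ for the field of meromorphic functions on a
connected Riemann surface $S$.

\begin{Def}
An {\it end} is a connected Riemann surface $S$ together with a proper
holomorphic map $x:S\to\Delta$.
\end{Def}

An end has finitely many sheets, but it may have infinitely many branch
points.

\begin{Def}
An {\it exponential curve} is a map
$$\gamma=(\zeta_1,\dots,\zeta_n,e^{\zeta_1},\dots,e^{\zeta_n}):S\to G^n,$$
where $S$ is an end, the functions $\zeta_j$ are holomorphic on $S$, and at
least one of them is unbounded on $\{p\in S:|x(p)|\ge1\}$.
\end{Def}

Since $S$ is connected, the Zariski closure of $\gamma(S)$ is irreducible.

\begin{Th}\label{T:general}
Let $\gamma:S\to G^n$ be an exponential curve and $W$ the Zariski closure of
$\gamma(S)$. Let $V\subset W$ be a variety of codimension one in $W$ that is
not a cylinder. Then $\gamma(S)\cap V$ is Zariski dense in $V$.
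\end{Th}

The proof is given in Section 6.

\section{Nested varieties that are not cylinders}

To apply Theorem~\ref{T:general} we need an exponential curve whose Zariski
closure is prescribed.

\subsection{Construction of the curve}

\begin{Lemma}\label{L:curve}
Let $V\subset G^n$ be an additively free variety on which
$w_1,\dots,w_{n-1}$ are independent. Let $V'$ be the Zariski closure of the
image of $V$ under the projection that forgets $w_n$. Then $V'\times\C^\times$
is the Zariski closure of an exponential curve.
\end{Lemma}
\begin{proof}
Put $F_j=\C(z_1,w_1,\dots,z_{j-1},w_{j-1},z_j)\subset\C(V)$. Let
$i_1<\dots<i_d$ be the indices of the independent coordinates among the $z_j$.
Since $z_1$ is not constant, $i_1=1$. The set
$$\Sigma=\{\alpha\in\C:\ \mu z-\alpha z_1\text{ is constant on $V$ for some }
\mu\in\Q^n\}$$
is a $\Q$-vector space of dimension at most $n$. Choose
$c_2,\dots,c_d\in\C$ linearly independent over $\Q$ modulo $\Sigma$.

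By induction on $j$ we construct an end $S_j$ and an embedding
$\iota:F_j\to\M(S_j)$ over $\C$ such that the functions
$\zeta_i=\iota(z_i)$, $i\le j$, have the following properties:
\begin{itemize}
\item[(a)] they are holomorphic, and one of them is unbounded on
$\{|x|\ge1\}$;
\item[(b)] $\iota(w_i)=e^{\zeta_i}$ for $i<j$;
\item[(c)] $\zeta_{i_k}=e^{c_k\zeta_1}$ whenever $k\ge2$ and $i_k\le j$.
\end{itemize}
For $j=1$ take $S_1=\Delta$ and $\zeta_1=x$.

Suppose that $S_j$ and $\iota$ have been constructed. The functions
\begin{equation}\label{e:exponents}
c_2\zeta_1,\ \dots,\ c_d\zeta_1,\ \zeta_1,\ \dots,\ \zeta_j
\end{equation}
are linearly independent over $\Q$ modulo constants. Indeed, suppose that
$\sum_{i\le j}\mu_i\zeta_i+\beta\zeta_1$ is constant, where
$\beta=\sum b_kc_k$ and $\mu_i,b_k\in\Q$. Since $\iota$ is injective,
$\beta\in\Sigma$. Hence all $b_k$ vanish, and then all $\mu_i$ vanish because
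$V$ is additively free.

By Ax's theorem (Theorem~\ref{T:Ax}), the functions \eqref{e:exponents} and
their exponentials generate a field of transcendence degree at least $d+j$.
By (b) and (c), this field is algebraic over the field generated by the $d+j$
functions
\begin{equation}\label{e:basis}
\zeta_1,\ e^{c_2\zeta_1},\ \dots,\ e^{c_d\zeta_1},\
e^{\zeta_1},\ \dots,\ e^{\zeta_j}.
\end{equation}
So the functions \eqref{e:basis} are algebraically independent. The field
$\iota(F_j)$ is algebraic over the field generated by $\zeta_1$, the
$e^{c_k\zeta_1}$ with $i_k\le j$, and the $e^{\zeta_i}$ with $i<j$. In
particular,
\begin{equation}\label{e:trans}
e^{\zeta_j}\text{ is transcendental over }\iota(F_j).
\end{equation}

Let $j<n$. Since $w_j$ is independent, \eqref{e:trans} allows us to extend
$\iota$ to $F_j(w_j)$ by $\iota(w_j)=e^{\zeta_j}$. If $j+1=i_k$ for some $k$,
then $e^{c_k\zeta_1}$ is transcendental over $\iota(F_j(w_j))$, by the
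independence of \eqref{e:basis}. In this case put $S_{j+1}=S_j$ and
$\zeta_{j+1}=e^{c_k\zeta_1}$.

Otherwise $z_{j+1}$ is algebraic over $F_j(w_j)$. The image of its minimal
polynomial under $\iota$ has a root $\zeta_{j+1}\in\M(S')$, where $S'$ is a
connected finite branched cover of $S_j$ \cite[\S 8]{Fo}. This extends
$\iota$ to an embedding $F_{j+1}\to\M(S')$. There are two cases.

If $\zeta_{j+1}$ has no poles, put $S_{j+1}=S'$. This is an end, and (a) holds
because $S'\to S_j$ is surjective.

If $\zeta_{j+1}$ has a pole $p$, choose a coordinate disc $\{|\tau|<2\}$ in
$S'$ that is centered at $p$ and contains no other pole. Put
$S_{j+1}=\{0<|\tau|<2\}$ with the new map $x=1/\tau$, and restrict all
functions to $S_{j+1}$. Restriction is an embedding of fields. Property (a)
holds because $\zeta_{j+1}$ is unbounded near $p$. This completes the
induction.

For $j=n$ we obtain an exponential curve. Since $F_n=\C(V')$, the embedding
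$\iota$ and \eqref{e:trans} show that its Zariski closure is
$V'\times\C^\times$.
\end{proof}

\subsection{Density of the solutions}

\begin{Th}\label{T:noncylinder}
Let $V\subset G^n$ be an additively free nested variety that is not a
cylinder. Then the exponential points of $V$ are Zariski dense in $V$.
\end{Th}
\begin{proof}
Let $V'$ be as in Lemma~\ref{L:curve}. If $w_n$ were independent, then $V$
would be the cylinder $V'\times\C^\times$. So $w_n$ is dependent, and
$w_1,\dots,w_{n-1}$ are independent. It follows that $V$ has codimension one
in $V'\times\C^\times$, which is the Zariski closure of an exponential curve
by Lemma~\ref{L:curve}. All points of this curve are exponential, so
Theorem~\ref{T:general} gives the result.
\end{proof}

The first statement of the next corollary answers the question about
\eqref{e:MM} in \cite[Section 1]{MM}.

\begin{Cor}
There is no nonzero polynomial $H\in\C[X,Y]$ such that $H(z,e^z)=0$ for all
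solutions $z$ of \eqref{e:MM}. There is no nonzero polynomial
$H\in\C[X,Y,Z]$ such that $H(z,e^z,e^{1/z})=0$ for all solutions $z$ of
\eqref{e:example}. In both equations any value of the root is allowed.
\end{Cor}
\begin{proof}
The surface $z_1^9+z_2^9=1$, $w_1+w_2=1$ is nested and additively free. It is
not a cylinder, and $z_1,w_1$ are algebraically independent on it.

The variety \eqref{e:exampleV} is additively free, since $z_3\notin\C(z_1)$
and $1,z_1,1/z_1$ are linearly independent. A subtorus preserving it acts
trivially on $w_1$, which is algebraic over $\C(z_1,z_3)$. It also preserves
$w_2+w_3=z_1$, so it acts trivially on $w_2$ and $w_3$. Thus
Theorem~\ref{T:noncylinder} applies in both cases.
\end{proof}

\section{Irredundant nested varieties}

An equation in several unknowns can define a variety that is both irredundant
and a cylinder. Its solutions then come in families of positive dimension, and
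we use these families to pass from a quotient to the variety itself.

\subsection{Adjoining an exponential}

\begin{Lemma}\label{L:leaf}
Let $U\subset G^s$ be an additively free variety such that every quotient of
rank $r$, $1\le r\le s$, has dimension greater than $r$. Then there is a
nonempty Zariski open set $U^\circ\subset U$ with the following property.
Near any exponential point of $U^\circ$, the exponential points of $U$ form a
connected complex manifold $X$ of dimension $\dim U-s$, and $X$ is Zariski
dense in $U$.
\end{Lemma}
\begin{proof}
Consider the derivations $D$ of $\C(U)$ over $\C$ with $Dw_j=w_jDz_j$ for all
$j$. They form a vector space over $\C(U)$ of dimension $l\ge\dim U-s\geq 1$.
Let $D_1,\dots,D_l$ be a basis, and let $C$ be the field of its common
constants. Such a derivation is determined by its values on the $z_j$, so the
matrix $(D_iz_j)$ has rank $l$.

Let $r$ be the rank of the lattice $\{\mu\in\Z^s:\mu z\in C\}$. For $\mu$ in
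this lattice we also have $w^\mu\in C$. Apply Theorem~\ref{T:Ax} to $s-r$
integral linear forms in $z$ that are linearly independent over $\Q$ modulo
$C$. It gives $\td_C\C(U)\ge s-r+l$, and therefore
$$\td_\C C\le r+(\dim U-s-l)\le r .$$
If $r>0$, the lattice defines a quotient of rank $r$ and dimension at most
$r$, contrary to the hypothesis. Hence $r=0$, $C=\C$ and $l=\dim U-s$.

So there is a smooth nonempty Zariski open set $U^\circ$ on which the forms
$dw_j/w_j-dz_j$ are pointwise linearly independent and the $D_i$ are regular.
Near an exponential point $p\in U^\circ$ the exponential points of $U$ form a
connected manifold $X$ of dimension $l$, and the vector fields $D_i$ are
tangent to $X$.

Let $R\subset\C(U)^s$ be the span of the vectors
$\Theta z=(\Theta z_1,\dots,\Theta z_s)$, where $\Theta$ runs over the
nonempty compositions of the $D_i$. The space $R$ is stable under each $D_i$.
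Applying $D_i$ to a vector of the reduced echelon basis of $R$ gives a vector
of $R$ whose pivot entries all vanish, hence zero. So this basis has entries in
$C=\C$, and it spans a subspace $R_0\subset\C^s$. After shrinking $U^\circ$ we
may assume that the values of the vectors $\Theta z$ span $R_0$ at every point
of $U^\circ$.

Suppose that $\mu z$ is constant on $X$. Then $\mu\cdot\Theta z(p)=0$ for all
$\Theta$, so $\mu$ annihilates $R_0$. Thus $D_i(\mu z)=0$ for all $i$, which
means that $\mu z\in\C$ and $\mu=0$. We can now apply Theorem~\ref{T:Ax} to the
coordinate functions on $X$. Their Jacobian has rank $l$, since $z$ embeds $X$
in $\C^s$. Hence the Zariski closure of $X$ has dimension at least
$s+l=\dim U$.
\end{proof}

\begin{Lemma}\label{L:lift}
Let $n\ge2$, and let $V=V'\times\C^\times\subset G^n$ be an additively free
variety, where the last factor has the coordinate $w_n$. Let
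$U\subset G^{n-1}$ be the quotient that forgets $z_n$ and $w_n$. Suppose that
$U$ satisfies the hypothesis of Lemma~\ref{L:leaf} and that its exponential
points are Zariski dense. Then the exponential points of $V$ are Zariski
dense.
\end{Lemma}
\begin{proof}
Either $V'=U\times\C$, or the map $V'\to U$ is generically finite. In the
second case shrink $U^\circ$ so that $V'\to U$ is a finite unramified covering
over $U^\circ$. Choose an exponential point of $U^\circ$ and a small manifold
$X$ through it as in Lemma~\ref{L:leaf}. Let $X'\subset V'$ be $X\times\C$ in
the first case, and a lift of $X$ in the second. Then $X'$ is a connected
manifold of dimension $\dim V'-(n-1)=\dim V-n$, and it is Zariski dense in
$V'$.

The graph of $w_n=e^{z_n}$ over $X'$ consists of exponential points of $V$.
No $\mu z$ with $\mu\ne0$ is constant on this graph, because $X'$ is Zariski
dense in $V'$ and $V$ is additively free. By Theorem~\ref{T:Ax}, the Zariski
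closure of the graph has dimension at least $n+\dim X'=\dim V$.
\end{proof}

\subsection{Density of the solutions}

\begin{Th}\label{T:main}
Let $V\subset G^n$ be an additively free, irredundant nested variety. Then the
exponential points of $V$ are Zariski dense in $V$. In particular,
Conjecture~\ref{Conj:EAC} holds for all perfectly rotund nested varieties.
\end{Th}
\begin{proof}
We use induction on $n$. By Theorem~\ref{T:noncylinder} we may assume that $V$
is a cylinder. If $n=1$, then $V=G^1$, and the statement holds because $e^z$
is a transcendental function.

Let $n\ge2$. After a change of basis, $V$ has the form $V'\times\C^\times$ of
Lemma~\ref{L:lift}. The quotient $U$ in that lemma is additively free. Every
quotient of $U$ of rank $r\geq 1$ is a quotient of $V$ with $r<n$, so its
dimension is greater than $r$. Thus $U$ is irredundant and satisfies the
hypothesis of Lemma~\ref{L:leaf}. By Lemma~\ref{L:quotient}, $U$ is nested
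after a change of basis. Its exponential points are Zariski dense by
induction, and Lemma~\ref{L:lift} finishes the proof.
\end{proof}

\begin{Remark}\label{R:redundant}
Suppose that an additively free nested variety is not irredundant. By
Lemma~\ref{L:quotient} it has a nested quotient of rank $r<n$ and dimension
$r$, that is, an equation in one unknown. Density in $V$ then says that the
remaining exponentials satisfy no unexpected relation on a countable set of
roots. For instance, it implies that for every $c\ne0$ the numbers
$c\cosh\cosh(z^2)$, where $e^z=z$, are not all integers, and it makes similar
claims for towers of any height. We do not know how to prove such statements
in general.
\end{Remark}

\section{Proof of Theorem~\ref{T:general}}

We use the notation and the results of Appendix A. In particular $f'=df/dx$.

The field $\M(\Delta)(\zeta_1,\dots,\zeta_n)$ is a finite extension of
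$\M(\Delta)$. It is generated by a linear combination $\theta$ of the
$\zeta_j$ with constant coefficients, and it is the function field of an end
$S_1$ onto which $S$ maps \cite[\S8]{Fo}. The $\zeta_j$ are holomorphic on
$S_1$, and passing to $S_1$ does not change the image of $\gamma$. So we may
assume that $\theta$ separates the points of a generic fiber of $x$.

Put
$$T(r)=\sum_{j=1}^n\av{|\Re\zeta_j|}_r
=\sum_{j=1}^n\bigl(m(r,e^{\zeta_j})+m(r,e^{-\zeta_j})\bigr).$$
A nonnegative function of $r$ is called {\it negligible} if, for every
$\varepsilon>0$, it is at most $\varepsilon T(r)$ outside a set of finite
Lebesgue measure. We write $\eta(r)$ for a negligible function that may change
from line to line. A change of basis alters $T(r)$ by a factor bounded above
and below, so it does not affect this notion.

\subsection{Functions of negligible growth}

\begin{Lemma}\label{L:small}
The functions $\log r$ and $T(r,\zeta_j)$ are negligible. So is $N(r,B)$,
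where $B\subset S$ is the set of branch points of $x$.
\end{Lemma}
\begin{proof}
For $L>0$ let
$$\psi_L(a)=\frac1\pi\int_{-L}^L\log|a-is|\,ds,\qquad a\in\C .$$
The Laplacian of $|\Re a|$ is twice the length measure on the imaginary axis,
and the Laplacian of $\psi_L$ is its restriction to $[-iL,iL]$. Hence
$|\Re a|-\psi_L(a)$ is subharmonic. It follows that
$\av{|\Re\zeta_j|-\psi_L(\zeta_j)}_r$ is a convex function of $\log r$, and so
it is at least $-O_L(\log r)$. Since
$\psi_L(a)\ge\frac{2L}\pi\log^+|a|-O_L(1)$, we get
\begin{equation}\label{e:zeta}
T(r,\zeta_j)=m(r,\zeta_j)\le\frac\pi{2L}\,T(r)+O_L(\log r).
\end{equation}

The function $T(r)$ is also convex in $\log r$, so $T(r)/\log r$ has a limit in
$[0,\infty]$. Suppose that the limit is finite, and choose $j$ such that
$\zeta_j$ is unbounded on $\{|x|\ge1\}$. By \eqref{e:zeta},
$m(r,\zeta_j)=O(\log r)$. The elementary symmetric functions of the values of
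$\zeta_j$ on a fiber are then holomorphic functions on $\Delta$ with
characteristic $O(\log r)$, so they have at most poles at infinity. Thus for
large $|x|$ the branches of $\zeta_j$ are given by Puiseux series. One of them
has a leading term $cx^\alpha$ with $\alpha>0$. This gives
$T(r)\ge c_1r^\alpha$ for large $r$ and some $c_1>0$, a contradiction.
Therefore $\log r=o(T(r))$. Since $L$ in \eqref{e:zeta} is arbitrary,
$T(r,\zeta_j)=o(T(r))$ as well.

Finally, the discriminant of the values of $\theta$ on a fiber is a nonzero
holomorphic function on $\Delta$ that vanishes on $x(B)$. Its characteristic is
$O(m(r,\theta)+1)$. By Jensen's formula $N(r,B)=O(m(r,\theta)+\log r)$, which
is negligible.
\end{proof}

Let $K$ be the set of $f\in\M(S)$ such that $T(r,f)$ is negligible. By
\eqref{e:arith} and \eqref{e:FMT}, $K$ is a field, and by Lemma~\ref{L:small}
it contains the $\zeta_j$.

\begin{Lemma}\label{L:logder}
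Let $f\in\M(S)$ be nonzero, with $T(r,f)\le cT(r)+\eta(r)$ for a constant $c$.
Let $E$ be the set of its zeros and poles. If $N(r,E)$ is negligible, then
$f'/f\in K$. In particular, $K$ is closed under differentiation.
\end{Lemma}
\begin{proof}
The poles of $f'/f=(df/f)/dx$ lie in $E\cup B$, and their orders are at most
the number of sheets of $S$. So $N(r,f'/f)$ is negligible. By
Theorem~\ref{T:LDL}, so is $m(r,f'/f)$. A nonzero $f\in K$ satisfies the
hypotheses by \eqref{e:FMT}, and hence $f'=f\cdot(f'/f)\in K$.
\end{proof}

The set $\Lambda=\{\mu\in\Z^n:e^{\mu\zeta}\in K\}$ is a subgroup of $\Z^n$. It
is saturated, since $T(r,f^a)=aT(r,f)$ for positive integers $a$. It is
proper, since $T(r)$ is not negligible. After a change of basis we may assume
that $\Lambda=\Z^s\times\{0\}$ with $q=n-s\ge1$. Put
$$y=(y_1,\dots,y_q)=(e^{\zeta_{s+1}},\dots,e^{\zeta_n}).$$
Then $y^\mu\notin K$ for nonzero $\mu\in\Z^q$. By Lemma~\ref{L:logder}, each
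line $Ky^\mu$ is stable under differentiation.

\begin{Lemma}\label{L:Borel}
The functions $y_1,\dots,y_q$ are algebraically independent over $K$.
\end{Lemma}
\begin{proof}
This is Borel's classical argument. Take a relation $\sum a_\mu y^\mu=0$ with
nonzero $a_\mu\in K$ and with the least possible number of terms. It has at
least two terms, and after dividing by one of them we may assume that one term
is $1$. Differentiation gives a shorter relation, so every $a_\mu y^\mu$ is
constant. Then $y^\mu\in K$ for some $\mu\ne0$, a contradiction.
\end{proof}

\subsection{The equation of the hypersurface}

Let
$$A=\C[\zeta_1,\dots,\zeta_n,e^{\pm\zeta_1},\dots,e^{\pm\zeta_s}]\subset K,$$
and let $K_0$ be the fraction field of $A$. The elements of $A$ are
holomorphic on $S$. The coordinate ring of $W$ is $A[y^{\pm1}]$, and by
Lemma~\ref{L:Borel} this is a ring of Laurent polynomials over $A$. In other
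words, $W=W_0\times(\C^\times)^q$, where $W_0$ has coordinate ring $A$.

Let $\mathfrak p\subset A[y^{\pm1}]$ be the ideal of $V$. We claim that
$\mathfrak p\cap A=0$. Otherwise $V\subset V_0\times(\C^\times)^q$ for an
irreducible proper subvariety $V_0$ of $W_0$. Since $V$ has codimension one,
this inclusion is an equality, and $V$ is a cylinder.

So $\mathfrak p$ generates a prime ideal of height one in the factorial ring
$K_0[y^{\pm1}]$. This ideal has a generator $P\in A[y]$ that is irreducible in
$K_0[y]$ and has at least two terms. Since $\mathfrak p$ is finitely
generated, there is a nonzero $h\in A$ with
$h\mathfrak p\subset PA[y^{\pm1}]$. We regard the elements of $A[y^{\pm1}]$
as holomorphic functions on $S$. Then
\begin{equation}\label{e:onV}
P(p)=0\ \text{ and }\ h(p)\ne0\quad\Longrightarrow\quad\gamma(p)\in V.
\end{equation}

Let $Q\in A[y^{\pm1}]\setminus\mathfrak p$. To prove the theorem we must find
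$p\in S$ with $\gamma(p)\in V$ and $Q(p)\ne0$. After multiplying by a monomial
we may assume that $Q\in A[y]$. Since $Q\notin\mathfrak p$, the polynomials $P$
and $Q$ are coprime in $K_0[y]$. Let $E_P$, $E_Q$, $E_h\subset S$ be the zero
sets of $P$, $Q$, $h$.

\subsection{Counting the zeros}

\begin{Lemma}\label{L:many}
The function $N(r,E_P)$ is not negligible.
\end{Lemma}
\begin{proof}
We have $T(r,P)\le(\deg P)\,T(r)+\eta(r)$. If $N(r,E_P)$ is negligible, then
$g=P'/P\in K$ by Lemma~\ref{L:logder}. Write $P=\sum a_\mu y^\mu$ and compare
coefficients in $P'=gP$, using Lemma~\ref{L:Borel}. We find that
$(a_\mu y^\mu)'=g\,a_\mu y^\mu$ for every $\mu$. So the ratio of two distinct
terms of $P$ is constant. This puts a nontrivial monomial in $K$, a
contradiction.
\end{proof}

\begin{Lemma}\label{L:few}
The function $N(r,E_P\cap E_Q)$ is negligible.
\end{Lemma}
\begin{proof}
Let $a=\deg P$ and $b=\deg Q$, and fix a large integer $m$. There are
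$D(m)=\binom{m+q}q$ monomials in $y$ of degree at most $m$. Among the
polynomials $y^\mu P$ and $y^\mu Q$ of degree at most $m$, where $\mu\ge 0$,
choose a basis $f_1,\dots,f_\delta$ of their span over $K_0$. Since $P$ and
$Q$ are coprime,
$$\delta=D(m-a)+D(m-b)-D(m-a-b).$$
Thus $D(m)-\delta$ is a second difference of a polynomial of degree $q$, and
\begin{equation}\label{e:codim}
D(m)-\delta=O(m^{q-2}).
\end{equation}

Let $L_t\subset A$ be the span over $\C$ of the products of at most $t$
coefficients of $P$ and $Q$, the empty product included. Its dimension $l_t$
grows at most polynomially in $t$. So we can fix $t$ with
\begin{equation}\label{e:Steinmetz}
l_{t+1}\le(1+m^{-2})\,l_t .
\end{equation}
Multiplying a basis of $L_t$ by $f_1,\dots,f_\delta$ gives $\nu=\delta l_t$
holomorphic functions $\varphi_1,\dots,\varphi_\nu$. They are linearly
independent over $\C$, and they vanish on $E_P\cap E_Q$. Their Wronskian
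$\Phi=\Wr(\varphi_1,\dots,\varphi_\nu)$ with respect to $x$ is therefore not
identically zero. From the identity
$\Wr(\tau g_1,\dots,\tau g_\nu)=\tau^\nu\Wr(g_1,\dots,g_\nu)$ we see that
\begin{equation}\label{e:order-nu}
\Phi\text{ vanishes to order at least }\nu\text{ at every point of }
(E_P\cap E_Q)\setminus B.
\end{equation}

Multiplying a basis of $L_{t+1}$ by the monomials of degree at most $m$ gives
$\nu_1=D(m)l_{t+1}$ functions $\chi_1,\dots,\chi_{\nu_1}$. Let $y^{\mu(i)}$ be
the monomial that occurs in $\chi_i$. Each $\varphi_j$ is a linear combination
of the $\chi_i$ with constant coefficients. The Wronskian is multilinear over
$\C$ and alternating. Hence $\Phi$ is a linear combination over $\C$ of the
Wronskians $\Wr(\chi_i:i\in J)$, where $J$ runs over the subsets of
$\{1,\dots,\nu_1\}$ with $\nu$ elements. All derivatives of $\chi_i$ lie in
$Ky^{\mu(i)}$, so
$$\Wr(\chi_i:i\in J)\in K\prod_{i\in J}y^{\mu(i)}
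=Ky^\sigma\prod_{i\notin J}y^{-\mu(i)},\qquad
\text{where }\sigma=\sum_{i=1}^{\nu_1}\mu(i).$$
Thus $y^{-\sigma}\Phi$ is a polynomial in $1/y_1,\dots,1/y_q$, with
coefficients in $K$, of degree at most $m(\nu_1-\nu)$. The $y_i$ have no zeros
or poles, so
$$T(r,y^{-\sigma}\Phi)\le m(\nu_1-\nu)\,T(r)+\eta(r).$$
Combining this with \eqref{e:order-nu}, \eqref{e:FMT} and
Lemma~\ref{L:small}, we obtain
$$N(r,E_P\cap E_Q)\le\frac{m(\nu_1-\nu)}\nu\,T(r)+\eta(r).$$
By \eqref{e:Steinmetz} and \eqref{e:codim},
$$\frac{m(\nu_1-\nu)}\nu\le\frac{m\,(D(m)-\delta)}\delta+\frac{D(m)}{m\delta}
=O(1/m),$$
where the implied constant depends only on $a$, $b$ and $q$. Since $m$ can be
taken arbitrarily large, the lemma follows.
\end{proof}

Since $h\in K$, the function $N(r,E_h)$ is negligible by \eqref{e:FMT}.
Lemmas~\ref{L:many} and~\ref{L:few} now show that $E_P$ is not contained in
$E_Q\cup E_h$. For $p\in E_P\setminus(E_Q\cup E_h)$ we have $Q(p)\ne0$, and
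$\gamma(p)\in V$ by \eqref{e:onV}. This proves Theorem~\ref{T:general}.
\qed

\section{Appendix A: Nevanlinna theory on an end}

The results of this appendix are classical for algebroid functions in the
plane. We include the proofs because we use them near an isolated singularity.

Let $x:S\to\Delta$ be an end with $k$ sheets. All estimates are for $r\ge2$.
For a function $u$ on $S$ put
$$\av{u}_r=\frac1{2\pi}\int_0^{2\pi}\sum_{x(p)=re^{i\vartheta}}u(p)\,
d\vartheta .$$
If $u$ is subharmonic, so is its sum over the fibers, and then $\av{u}_r$ is a
convex function of $\log r$. For a closed discrete set $E\subset S$ put
$$N(r,E)=\sum_{p\in E,\ 1<|x(p)|\le r}\log\frac r{|x(p)|}.$$
For $f\in\M(S)$ let $N(r,f)$ be the same sum over the poles of $f$, counted
with multiplicity. Put $m(r,f)=\av{\log^+|f|}_r$ and
$T(r,f)=m(r,f)+N(r,f)$. The definitions give
\begin{equation}\label{e:arith}
T(r,fg),\ T(r,f+g)\le T(r,f)+T(r,g)+k\log2 .
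\end{equation}

Jensen's formula for an annulus says the following. If $u$ is a difference of
subharmonic functions on $\Delta$ with Laplacian $2\pi\lambda$, then
\begin{equation}\label{e:Jensen}
\frac1{2\pi}\int_0^{2\pi}u(re^{i\vartheta})\,d\vartheta
=\int_1^r\lambda(\{1<|x|\le s\})\,\frac{ds}s+O(\log r).
\end{equation}
Applying it to the sum of $\log|f|$ over the fibers, for $f\ne0$, we get the
first main theorem:
\begin{equation}\label{e:FMT}
T(r,1/f)=T(r,f)+O(\log r).
\end{equation}

\begin{Th}[Lemma on the logarithmic derivative]\label{T:LDL}
For every nonzero $f\in\M(S)$,
$$m(r,f'/f)=O\bigl(\log(r+T(r,f))\bigr)$$
outside a set of values of $r$ of finite Lebesgue measure.
\end{Th}
\begin{proof}
We follow the averaging argument of Ahlfors and Nevanlinna. We may assume that
$f$ is not constant. Let $\omega(s)=\int_0^s(\pi/2+\arctan v)\,dv$. Then
$\omega''(s)=1/(1+s^2)$ and $\omega(s)\le\pi\max(s,0)$, and
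$\omega(s)=\pi\max(s,0)+o(|s|)$ as $|s|\to\infty$. Away from the zeros, the
poles and the branch points, the Laplacian of $\omega(\log|f|)$ in the
coordinate $x$ is
$$\rho=\frac{|f'/f|^2}{1+\log^2|f|}.$$
This density is locally integrable. The distributional Laplacian has point
masses only at the poles of $f$, and a pole of order $a$ carries the mass
$-2\pi^2a$. By \eqref{e:Jensen},
\begin{align*}
I(r):=\int_1^r\frac{ds}s\int_1^s\av{\rho}_\tau\,\tau\,d\tau
&=\av{\omega(\log|f|)}_r+\pi N(r,f)+O(\log r)\\
&\le\pi T(r,f)+O(\log r).
\end{align*}

A nondecreasing locally absolutely continuous function $J\ge1$ satisfies
$dJ/dr\le J^2$ outside a set of measure at most $1$, because
$\int J^{-2}\,dJ\le1$. Apply this to $1+I$ and to $1+r\,dI/dr$. Outside a set
of finite measure we get
$$\av{\rho}_r\le\bigl(1+r(1+I(r))^2\bigr)^2 .$$
Finally,
$\log^+|f'/f|\le\frac12\log(1+\rho)+\log\bigl(1+\bigl|\log|f|\bigr|\bigr)$.
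By concavity of the logarithm,
$$m(r,f'/f)\le\frac k2\log\bigl(1+\av{\rho}_r\bigr)
+k\log\bigl(1+m(r,f)+m(r,1/f)\bigr).$$
The theorem follows from these estimates and \eqref{e:FMT}.
\end{proof}

\section{Appendix B: Ax's theorem}

We use the following form of \cite[Theorem 3]{Ax}.

\begin{Th}[Ax]\label{T:Ax}
Let $F$ be a field of characteristic zero with derivations $D_1,\dots,D_l$,
and let $C$ be the field of their common constants. Let
$z_1,\dots,z_n\in F$ and $w_1,\dots,w_n\in F^\times$ satisfy
$D_iw_j=w_jD_iz_j$ for all $i$ and $j$. If $z_1,\dots,z_n$ are linearly
independent over $\Q$ modulo $C$, then
$$\td_CC(z_1,\dots,z_n,w_1,\dots,w_n)\ge n+\operatorname{rank}(D_iz_j).$$
\end{Th}

In particular, one can take for $F$ the field of meromorphic functions on a
connected coordinate chart of a complex manifold, with the partial derivatives
as the $D_i$. Then $C=\C$, and the theorem applies to $w_j=e^{z_j}$ for
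holomorphic functions $z_j$.

\end{document}
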